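\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\def\Q{\mathbb{Q}}
\def\K{\mathbb{K}}
\def\P{\mathbb{P}}
\def\A{\mathbb{A}}
\def\T{\mathsf{T}}
\def\E{\mathsf{E}}
\def\eps{\varepsilon}
\def\le{\leqslant}
\def\ge{\geqslant}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dlog}{dlog}

\title{The Bombieri--Lang Conjecture and Rudin's Problem\\ for Higher Powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Assuming the Bombieri--Lang conjecture, we prove that an arbitrary finite set $A$ of $k$th powers, $k\ge3$, contains $O(|A|^{k+\eps})$ solutions of $a_1+\dots+a_k=a_{k+1}+\dots+a_{2k}$, and that the $k$th powers form a $\Lambda(2k-4)$-set. The first bound is optimal, and both hold uniformly for the values of all polynomials of degree $k$. We also find the sharp exponent for the number of squares among the sums of two sets, which improves the sum-product bound for matchings.
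\end{abstract}

\section{Introduction}

A set of integers is a $\Lambda(p)$-set if the $L^p$ and $L^2$ norms are comparable on trigonometric polynomials with frequencies in it. Rudin \cite{Ru} asked whether the squares form a $\Lambda(p)$-set for all $p<4$, and Chang \cite{Ch} conjectured the endpoint form $\E(A)\ll|A|^{2+\eps}$ for every finite set $A$ of squares. For $k$th powers the critical exponent is $p=2k$, and the quantity to bound is the number $\T_k(A)$ of solutions to
\[
a_1+\dots+a_k=a_{k+1}+\dots+a_{2k},\qquad a_i\in A .
\]
Even when $A$ consists of the first $n$ powers, the expected estimate is Hooley's Hypothesis $K^*$ from the theory of Waring's problem \cite{Ho}, which is open for every $k\ge3$.

Cilleruelo and Granville \cite{CG} applied the Bombieri--Lang conjecture to such problems, through the uniform bound for rational points on curves \cite{CHM}. Shkredov and Solymosi \cite{SS} took this further. They obtained slightly more than $\E(A)\ll|A|^{8/3}$ for squares and $\E(A)\ll|A|^{5/2}$ for cubes, and they noted that $\E(A)\ll|A|^2$ for higher powers. All these bounds concern sums of two powers. We use the conjecture in all dimensions and reach sums of $k$ powers.

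\emph{All theorems below assume the Bombieri--Lang conjecture} (Conjecture \ref{BL}). A proof of it was recently announced by Alp\"oge, see \cite[Section 1.4]{Tu}; here it is a hypothesis.

\begin{theorem}\label{main}
Let $k\ge3$ and $\eps>0$. For any polynomial $f\in\Q[x]$ of degree $k$ and any finite set $A\subset f(\Q)$ one has
\[
\T_k(A)\ll_{k,\eps}|A|^{k+\eps}.
\]
\end{theorem}

The constant depends neither on $f$ nor on the size of the elements of $A$. Bounds of this diameter-free kind are known for points on convex curves \cite{Mu,CDW}, where a second, linear, equation is available.

\begin{corollary}\label{cor}
Under the same assumptions, for any $s\ge1$ and any finite set $H\subset\Q$,
\[
\T_s(A)\ll|A|^{s+\eps}+|A|^{2s-k+\eps},\qquad |kA|\gg|A|^{k-\eps},\qquad |A+H|\gg|A|^{1-\eps}|H|^{1-1/k}.
\]
\end{corollary}

The set $\{1,2^k,\dots,n^k\}$ shows that these bounds are optimal up to $\eps$. When $H\supset A$ is an arithmetic progression the last one gives $|A|\ll|H|^{1/k+\eps}$, where \cite{SS} has the exponent $1/2$ for $k>3$.

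A little below the critical exponent there is no loss at all.

\begin{theorem}\label{lambda}
Let $k\ge4$, let $f\in\Q[x]$ have degree $k$, and let $A\subset f(\Q)$ be finite. Then for any complex numbers $c_a$,
\[
\Big\|\sum_{a\in A}c_ae^{2\pi ia\theta}\Big\|_{2k-4}\ll_k\Big(\sum_{a\in A}|c_a|^2\Big)^{1/2}.
\]
In particular, the $k$th powers form a $\Lambda(2k-4)$-set.
\end{theorem}

The proof of Theorem \ref{main} needs $k\ge3$. For squares we treat two other problems from \cite{SS}.

\begin{theorem}\label{squares}
If $A,B\subset\Q$ have at most $n$ elements each, then $a+b$ is a square for $O_\eps(n^{3/2+\eps})$ pairs $(a,b)\in A\times B$. Consequently, for any $n$ distinct pairs of integers $(a_i,b_i)$,
\[
|\{a_i+b_i\}|+|\{a_ib_i\}|\gg_\eps n^{2/3-\eps}.
\]
\end{theorem}

The exponent $3/2$ is sharp for $A=B=[n]$ and replaces $9/5$ from \cite{SS}. For matchings the earlier conditional exponents were $4/7$ in \cite{AABL} and $3/5$ in \cite{SS}, and by \cite{ARS} one cannot go beyond $4/5$.

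Let us describe the proof of Theorem \ref{main}. Since $A$ is arbitrary, there is no pigeonhole principle for the values of sums, and the only way to produce rational points is to glue solutions along common coordinates. We glue them into a large grid and fix its boundary. This gives many points on a variety of general type. Fixing the ends of a long configuration is a familiar device in extremal graph theory \cite{BC,Ja}. The difficulty is that our points may all lie on a proper subvariety, about which the conjecture says nothing. We exclude this in Section \ref{sec:short}, by studying surfaces through a generic point of $\pm f(y_0)\pm\dots\pm f(y_k)=c$.

\section{Definitions}\label{sec:def}

For a finite set $A\subset\Q$ put $F_A(\theta)=\sum_{a\in A}e^{2\pi ia\theta}$. Norms are means over a period. Thus $\T_s(A)=\|F_A\|_{2s}^{2s}$ and $\E(A)=\T_2(A)$. The same integral shows that for any choice of signs
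\begin{equation}\label{signs}
|\{(a_1,\dots,a_{2s})\in A^{2s}:\ \pm a_1\pm\dots\pm a_{2s}=0\}|\le\T_s(A).
\end{equation}
We write $[n]=\{1,\dots,n\}$, and $kA$ is the $k$-fold sumset.

We keep track of exponents with Hrushovski's coarse dimension \cite{Hr}; a self-contained account is in \cite[Section 2.1]{BB}. Let $\K$ be an ultrapower of $\Q$ over a non-principal ultrafilter on $\mathbb N$, and let $\nu_n\to\infty$. The ultraproduct $Y$ of sets $Y_n$ has dimension $\delta(Y)=\lim\log|Y_n|/\log\nu_n$, the limit being taken along the ultrafilter. We fix such a set $X\subset\K$ with $\delta(X)\le1$, and $f\in\K[x]$ of degree $k\ge3$. The language is countable. It contains the ring operations, a predicate for $X$ and constants for the coefficients of $f$, and is enlarged so that $\delta$ is continuous.

For finite tuples $a,b$, let $\delta(a/b)$ be the infimum of $\delta(Y)$ over the $b$-definable sets $Y\ni a$, and let $\delta(a)=\delta(a/\emptyset)$. We apply $\delta$ only to tuples from $X$ and tuples algebraic over them, so its values are finite. The model-theoretic algebraic closure $\acl(b)$ is a subfield of $\K$ which is algebraically closed in $\K$. Denote by $L_b$ its algebraic closure in $\overline\K$. The following facts are standard.
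\begin{itemize}
\item $\delta(a/b)$ depends only on the type of $(a,b)$. One has $\delta(a/bb')\le\delta(a/b)$ and $\delta(aa'/b)=\delta(a/b)+\delta(a'/ab)$.
\item If $a\in\acl(b)$, then $\delta(a/b)=0$. So for a tuple $a$ from $X$, $\delta(a/b)$ is at most the transcendence degree of $a$ over $L_b$.
\item Every non-empty $\emptyset$-definable set $Y$ contains a point $a$ with $\delta(a)=\delta(Y)$.
\item If $b,b'$ have the same type and $e$ is any tuple, there is $a'$ such that $(a',b')$ has the type of $(a,b)$ and $\delta(a'/b'e)=\delta(a/b)$. We call $a'$ an \emph{independent copy} of $a$.
\end{itemize}

We say that $a$ is \emph{independent} of $e$ over $b$ if $\delta(a/be)=\delta(a/b)$. By additivity this implies $\delta(a_1/a_2be)=\delta(a_1/a_2b)$ for all subtuples $a_1,a_2$ of $a$. A tuple is \emph{free} if each coordinate has positive dimension over the others. The coordinates of a free tuple are algebraically independent over $L_\emptyset$.

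Tuples $u^1,\dots,u^N$ form a \emph{chain} with links $\xi_1,\dots,\xi_{N-1}$ if $\xi_t$ is a common subtuple of $u^t$ and $u^{t+1}$, and $u^{t+1}$ is independent of $u^1,\dots,u^t$ over $\xi_t$. Then
\begin{equation}\label{chain}
\delta(u^1\cdots u^N)=\sum_t\delta(u^t)-\sum_t\delta(\xi_t).
\end{equation}
Chains have the \emph{Markov property}: an interval $u^I$ of members is independent of all the other members over the links $\partial I$ at its ends. Indeed, let $\lambda$ be the sum of the dimensions of the left and right remainders over their links. By \eqref{chain} the whole chain has dimension $\delta(u^I)+\lambda$, while the two remainders together have dimension at most $\delta(\partial I)+\lambda$.

\section{Preliminaries}

\begin{conjecture}[Bombieri--Lang]\label{BL}
On a positive-dimensional variety of general type over a number field, the rational points are not Zariski dense.
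\end{conjecture}

We use Abramovich's theorem \cite{Ab}: if $\mathcal Z\to B$ is a smooth projective family of positive-dimensional complex varieties of general type over an irreducible base, then some fibered power $\mathcal Z^n_B$ dominates a positive-dimensional variety of general type. The first lemma is a form of the uniformity argument of \cite{CHM,AV}. A pluricanonical form of a function field is \emph{regular} if it has no pole along any divisorial valuation.

\begin{lemma}\label{uniform}
Let $a,b$ be tuples from $\K$. Suppose that $L_b(a)$ is algebraic over the field generated over $L_b$ by ratios of regular pluricanonical forms of $L_b(a)/L_b$. Then $a\in\acl(b)$.
\end{lemma}

\begin{proof}
Otherwise the locus $Z$ of $a$ over $\acl(b)$ is a geometrically irreducible variety of general type and of positive dimension. The polynomials of degree at most $d$ vanishing on $Z(\K)$ form a subspace definable over $\acl(b)$, so its reduced echelon basis has coefficients in $\acl(b)$. These polynomials vanish at $a$, hence on $Z$. Thus $Z(\K)$ is dense in $Z$.

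Take a smooth projective model of $Z$ over a finitely generated subfield of $\K$, and spread it out to a family $\mathcal Z\to B$ over $\Q$ with fibers of general type. The base is geometrically irreducible, because $\Q$ is algebraically closed in $\K$. Every non-empty open subset of $\mathcal Z^n_B$ defined over $\Q$ meets the generic fiber. So it has a $\K$-point, and therefore a $\Q$-point. Hence $\mathcal Z^n_B(\Q)$ is dense for all $n$. After specialization, the map in Abramovich's theorem and its target are defined over a number field. This contradicts Conjecture \ref{BL}.
\end{proof}

Next we recall why differential forms pass to a subvariety through a generic point. Let $L_0\subset L_1$ be algebraically closed subfields of $\overline\K$, let $a$ be a tuple, and put $E_i=L_i(a)$. Let $w$ be a valuation of $E_0$ that is trivial on $L_0$. A top-degree form of $E_0/L_0$ has \emph{level at least $\lambda$} at $w$ if it is a sum of forms $\Phi\,\dlog\varphi_1\wedge\dots\wedge\dlog\varphi_d$ with $w(\Phi)\ge\lambda$. It is \emph{integral} at $w$ if it is a sum of forms $\Phi\,d\varphi_1\wedge\dots\wedge d\varphi_d$ with $w(\Phi),w(\varphi_i)\ge0$.

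\begin{lemma}\label{restrict}
There is an injective $E_0$-linear map $\rho$ from top-degree forms of $E_0/L_0$ to top-degree forms of $E_1/L_1$ with the following property. Let $w$ be a divisorial valuation of $E_1/L_1$. If $\omega$ is integral at $w$, then $\rho(\omega)$ has no pole along $w$. If $\omega$ has level at least $\lambda$, then $\rho(\omega)$ has order at least $\lambda-1$.
\end{lemma}

\begin{proof}
Take transcendence bases $(s_j)$ of $L_1/L_0$ and $t_1,\dots,t_e$ of $E_1/L_1$. The differentials of $E_0$ span a $d$-dimensional subspace of $\Omega_{E_1/L_0}$ which maps onto $\Omega_{E_1/L_1}$. So, after renumbering, the coefficient of $ds_1\wedge\dots\wedge ds_{d-e}\wedge dt_1\wedge\dots\wedge dt_e$ in a non-zero form $\omega$ is non-zero. Let $\rho(\omega)$ be this coefficient times $dt_1\wedge\dots\wedge dt_e$. A change of the $t_i$ alters each $\partial/\partial s_j$ by a derivation over $L_1$, so it does not change $\rho$.

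Given $w$, choose the $t_i$ to be local coordinates in which its divisor is $t_1=0$. All the derivations $\partial/\partial s_j$, $\partial/\partial t_i$ preserve the valuation ring, which gives the first claim. If $\partial$ is one of $\partial/\partial s_j$, $t_1\partial/\partial t_1$ or $\partial/\partial t_i$ with $i\ge2$, then $w(\partial\varphi/\varphi)\ge0$ for all $\varphi\ne0$. This gives the second claim.
\end{proof}

We apply this to residue forms. Let $L\supset L_\emptyset$ be an algebraically closed field, let $S$ be a smooth projective variety over $L$, and let $x_1,\dots,x_m$ be algebraically independent over $L(S)$. Consider equations, which we call \emph{rows},
\begin{equation}\label{rows}
c_t=h_t+\sum_ib_{ti}f(x_i),\qquad h_t\in L(S),
\end{equation}
where the integer matrix $(b_{ti})$ has linearly independent rows. The $c_t$ are then algebraically independent over $L$. Put $L_0=\overline{L(c)}$ and $E_0=L_0\cdot L(S)(x)$. A top-degree form $\theta$ on $S$ defines the top-degree form
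\[
[\theta]=\frac{\theta\wedge dx_1\wedge\dots\wedge dx_m}{\bigwedge_t dc_t}
\]
of $E_0/L_0$. For $\Pi\subset[m]$ let $\rk\Pi$ be the rank of the corresponding columns. For an integer-valued valuation $w$ of $E_0$, trivial on $L_0$, put
\[
p_i=\max(0,-w(x_i)),\qquad \Pi_n=\{i:\ p_i\ge n\}\quad(n\ge1).
\]

\begin{lemma}\label{level}
Let $\theta$ generate the canonical sheaf at the center of $w$ on $S$. Put $\iota=0$ if this center is the generic point, and $\iota=1$ otherwise. Suppose that in each linear combination of rows which involves no variable from $\Pi_1$, the combination of the $h_t$ is regular at the center. Then $[\theta]$ has level at least
\[
\iota+\sum_{n\ge1}\big(k\rk\Pi_n-|\Pi_n|\big)
\]
at $w$, and it is integral at $w$ if $\Pi_1=\emptyset$.
\end{lemma}

\begin{proof}
Choose greedily a basis $\beta\subset\Pi_1$ of the columns of $\Pi_1$, so that $|\beta\cap\Pi_n|=\rk\Pi_n$ for all $n$. After row operations, only the first $|\beta|$ rows involve $\Pi_1$. The remaining rows define a morphism over $L$ to an affine space, on a neighborhood of the center $z$ of $w$ in $S\times\A^{m-|\Pi_1|}$. As $w$ is trivial on $L(c)$, the point $z$ lies on the generic fiber, which is smooth because the characteristic is zero. Take local coordinates $u_1,\dots,u_l$ on this fiber at $z$. If $\iota=1$, then $z$ is not a generic point of the fiber, and we may assume that $w(u_1)\ge1$. Using the first $|\beta|$ rows to eliminate $dx_i$, $i\in\beta$, we get
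\[
[\theta]=(\text{unit})\cdot\frac{du_1\wedge\dots\wedge du_l\wedge\bigwedge_{i\in\Pi_1\setminus\beta}dx_i}{\prod_{i\in\beta}f'(x_i)} .
\]
This is integral if $\Pi_1=\emptyset$. Its level is at least
\[
\iota+(k-1)\sum_{i\in\beta}p_i-\sum_{i\in\Pi_1\setminus\beta}p_i=\iota+k\sum_{i\in\beta}p_i-\sum_{i\in\Pi_1}p_i ,
\]
as required.
\end{proof}

When $S$ is a point we take $h_t=0$ and write $\omega=[1]$. Since $w(c_t)=0$, the deepest pole in a row occurs at least twice. So no row meets $\Pi_n$ in exactly one variable.

\begin{lemma}\label{criterion}
Let the coordinates of $x\in\K^m$ be algebraically independent over $L_\emptyset$, let $S$ be a point, and let $c_t\in\acl(b)$ for all $t$. Suppose that
\begin{equation}\label{excess}
k\rk\Pi-|\Pi|\ge2
\end{equation}
for every non-empty set $\Pi$ of variables that meets no row exactly once. Then $x\in\acl(b)$.
\end{lemma}

\begin{proof}
At any $w$, either $\omega$ and all $x_i\omega$ are integral, or $\omega$ has level at least $2\max_ip_i$ and all these forms have level at least $1$. By Lemma \ref{restrict} with $L_1=L_b$, the forms $\rho(\omega)$ and $x_i\rho(\omega)$ are regular. Now apply Lemma \ref{uniform}.
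\end{proof}

\section{Higher powers as $\Lambda(p)$-sets}

\begin{proof}[Proof of Theorem \ref{lambda}]
Put $s=k-2$. In this proof the language consists of the ring operations and the coefficients of $f$. Let $f\in\K[x]$ have degree $k$ and let $x\in\K^s$. Choose $J\subset[s]$ so that $x_J$ is a transcendence basis of $L_\emptyset(x)$. Then $x\in\acl(x_J)$. Lemma \ref{criterion}, applied to the single row $c_J=\sum_{i\in J}f(x_i)$, gives $x_J\in\acl(c_J)$, because $k-|\Pi|\ge2$.

Each of these two statements is witnessed by a formula with boundedly many solutions. By compactness, finitely many such formulas suffice for all $f$ and $x$. Hence there is $C=C(k)$ with the following property. For every $f\in\Q[x]$ of degree $k$, the space $\Q^s$ splits into at most $C$ sets $\Omega$, each with an index set $J$, such that $x\mapsto x_J$ is at most $C$-to-one on $\Omega$ and $x_J\mapsto c_J$ is at most $C$-to-one on the image.

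Choose one preimage under $f$ of each $a\in A$ and give it the weight $c_a$. All other rationals get weight zero. Normalize so that $\sum|c_a|^2=1$, and let $W(x)$ be the product of the weights of the coordinates of a tuple $x$. Expand $(\sum c_ae^{2\pi ia\theta})^s$ and consider the terms with $x\in\Omega$. Group them by $u=x_{[s]\setminus J}$. By the triangle inequality, Parseval's identity and the Cauchy--Schwarz inequality, their sum has $L^2$ norm at most
\[
\sum_u|W(u)|\Big(C\sum_{x_J:\,(x_J,u)\in\Omega}|W(x_J)|^2\Big)^{1/2}\le\Big(C\sum_{x\in\Omega}|W(x_J)|^2\Big)^{1/2}\le C .
\]
It remains to sum over the sets $\Omega$.
\end{proof}

\section{Relations with at most $k+1$ terms}\label{sec:short}

The following proposition is the geometric part of the proof of Theorem \ref{main}.

\begin{proposition}\label{short}
Let $y\in X^m$ be free and let $b$ be a tuple from $X$. Suppose that a signed sum $c=\sum_i\pm f(y_i)$ lies in $\acl(b)$ and that $\delta(y/b)>1$. Then
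\begin{enumerate}
\item[(i)] $m\ge k+1$;
\item[(ii)] if $m=k+1$, then no $y_i$ lies in $\acl(b)$, and $y$ has transcendence degree at least $3$ over $L_b$.
\end{enumerate}
\end{proposition}

Clearly $m\ge3$. Both parts use the same construction. Take indices $i_0,\dots,i_N$ with $i_{t-1}\ne i_t$, and form a chain of copies $(y^t,b^t)$, $t\in[N]$, of $(y,b)$ with links
\[
\xi_t=y^t_{i_t}=y^{t+1}_{i_t}.
\]
Put also $\xi_0=y^1_{i_0}$, $\xi_N=y^N_{i_N}$ and $e=(b^1,\dots,b^N,y^1,y^N)$. By \eqref{chain}, for large $N$,
\begin{equation}\label{positive}
\delta(y^1\cdots y^N/e)\ge N\delta(y/b)-(N-1)-2m>0 .
\end{equation}
List the coordinates block by block, going outwards from any block $t$ and listing each link once. By freeness and the Markov property, each coordinate outside block $t$ has positive dimension over $b^t$ and the coordinates listed before it. So these coordinates are algebraically independent over $L_{(y^t,b^t)}$.

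Each block gives a row. We absorb $f(\xi_0)$ and $f(\xi_N)$ into the left-hand sides $c_t$, which then lie in $\acl(e)$. The rows lie along a path: each has $m-2$ variables of its own and shares one with the next. Let $\Pi$ be a non-empty set of variables on such a path, meeting exactly $R$ rows. Suppose that each of these rows contains an element of $\Pi$ that does not occur in the next row. Then
\begin{equation}\label{path}
\rk\Pi=R,\qquad|\Pi|\le(m-1)R-1 .
\end{equation}
Indeed, those elements give a triangular submatrix. For the inequality, assign each variable to the last row containing it. Every row gets at most $m-1$ elements of $\Pi$, and the first of the $R$ rows gets at most $m-2$.

\begin{proof}[Proof of (i)]
Let $m\le k$. A set $\Pi$ that meets no row exactly once satisfies \eqref{path}, so $k\rk\Pi-|\Pi|\ge R+1\ge2$. Lemma \ref{criterion} now contradicts \eqref{positive}.
\end{proof}

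\begin{proof}[Proof of (ii)]
Write $y=(y_0,\dots,y_k)$. If $y_i\in\acl(b)$, then deleting $y_i$ contradicts (i). The transcendence degree is at least $2$, since $\delta(y/b)>1$. Suppose that it equals $2$.

\medskip
\noindent\emph{Step 1: the coordinate curves.} Put $L_{b,i}=\overline{L_b(y_i)}$, and let $C_i$ be the smooth projective curve with function field $L_{b,i}(y)$. Let $g_i$ be its genus and $d_{ij}$ the degree of $y_j$ on it, which is zero if $y_j$ is constant. Let $D_i$ be the degree of the maximum of the pole divisors of the $y_j$. This is the degree of the image of $C_i$ in $\P^k$.

Apply Lemmas \ref{restrict} and \ref{level} to the single row $\sum_{j\ne i}\pm f(y_j)$. We get a non-zero $1$-form on $C_i$ which is regular away from the poles of the $y_j$. At such a pole its order is at least $k\max_jp_j-\sum_jp_j-1$. There are at most $D_i$ poles, so $2g_i-2\ge(k-1)D_i-\sum_{j\ne i}d_{ij}$. Equivalently, for each $j\neq i$,
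\begin{equation}\label{curve}
2g_i-2+d_{ij}\ge\sum_{l\ne i,j}(D_i-d_{il})\ge0 .
\end{equation}
Call $i$ \emph{conic} if $g_i=0$ and $D_i=2$; in this case all $d_{ij}$ equal $2$. Call an ordered pair $(i,j)$ \emph{good} if $d_{ij}>0$ and $2g_i-2+d_{ij}>0$.

If $i$ is not conic, then $(i,j)$ is good for at least two values of $j$. For $g_i\ge1$ this holds because at least two coordinates vary on $C_i$. For $g_i=0$, inequality \eqref{curve} shows that all $d_{ij}\ge2$, and that $d_{ij}=2$ forces the other $k-1$ degrees to equal $D_i>2$.

\medskip
\noindent\emph{Step 2: at most one index is conic.} (For related results on rational surfaces in hypersurfaces see \cite{BS}.) Suppose that $0$ and $1$ are conic. Put $y'=(y_1,\dots,y_k)$, $\tau=c\mp f(y_0)$ and $L_0=\overline{L_\emptyset(\tau)}$. The point $y'$ is generic over $L_0$ on the smooth hypersurface $Y\subset\P^k$ with affine equation $\sum_{j\ge1}\pm f(y_j)=\tau$. The section $Y_\infty$ at infinity is a smooth hypersurface of degree $k$ in $\P^{k-1}$ defined over $\Q$, so its canonical class is trivial.

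The conic $C_0\subset Y$ passes through a generic point, so its normal bundle is globally generated \cite[Theorem II.3.11]{Ko}. As $-K_Y$ is the hyperplane class, this bundle has degree zero, and so it is trivial. Hence the map from the universal conic to $Y$ is \'etale along $C_0$. Let $\alpha\in C_0\cap Y_\infty$. Then the point $[C_0]$ of the Hilbert scheme is algebraic over $L_0(y')$, and also over $L_0(\alpha)$. It has transcendence degree at least $k-2$ over $L_0$, because $y'\in C_0$. Therefore $\alpha$ is a generic point of $Y_\infty$ over $L_0$, and it is algebraic over $L_\emptyset(y')$.

We claim that $\alpha$ is defined over $L_b$. Take a smooth projective model of $L_b(y)$ on which $y_0$ and $y_1$ are morphisms to $\P^1$. Since $d_{01}=D_0$, the point $\alpha$ is a pole of $y_1$ on $C_0$. Thus it comes from the generic point of a component of $y_1^{-1}(\infty)$. This component is a rational curve, because $g_1=0$. By L\"uroth's theorem $L_b(\alpha)$ is either $L_b$ or the function field of $\P^1$. In the second case Lemma \ref{restrict}, applied to a regular top-degree form on $Y_\infty$, gives a non-zero regular $1$-form on $\P^1$. This proves the claim.

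The field $L_2=\overline{L_\emptyset(\alpha,y_1)}$ therefore has transcendence degree $k-1$ over $L_\emptyset$, and it lies in $\overline{L_\emptyset(y')}$. So $L_2(y')$ is the function field of a curve $\Gamma$, and $c$ is transcendental over it. The tuple $y$ has transcendence degree one over $\overline{L_2(c)}\subset L_{b,1}$. Hence $C_1$ is a component of the fiber product of the two covers
\[
\tau:\Gamma\to\P^1,\qquad y_0\mapsto c\mp f(y_0).
\]
The finite branch points of the first cover lie in $L_2$, and those of the second do not. Since $\A^1$ is simply connected, the covers are linearly disjoint. So $\tau$ has degree $d_{10}=2$ on $\Gamma$, and it has a finite branch point $\tau_0$. The $k$ distinct roots of $c\mp f(y_0)=\tau_0$ are then branch points of the double cover $y_0:C_1\to\P^1$. As $g_1=0$ and $k\ge3$, this is impossible.

\medskip
\noindent\emph{Step 3: sections attached to a good pair.} Let $(i,j)$ be good. Take a smooth projective model $S$ of $L_b(y)$ on which $y_i,y_j$ are morphisms to $\P^1$ and no $(-1)$-curve is contracted by both. Let $F_i,F_j$ be their pole divisors and put $P=K_S+F_i+F_j$. The divisor $F_i+F_j$ is nef and big, because $d_{ij}>0$.

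Apply Lemmas \ref{restrict} and \ref{level} to the single row $c=\sum\pm f(y_l)$. Along a divisor where some coordinate has a pole, the resulting $2$-form has order at least $k\max_lp_l-\sum_lp_l-1\ge-p_i-p_j$. Elsewhere it has no pole. So $P$ is effective. A curve having negative intersection with $P$ would be a $(-1)$-curve contracted by $y_i$ and $y_j$, so $P$ is nef.

By the basepoint-free theorem \cite[Theorem 3.3]{KM}, some multiple $\mu P$ has no base points. Since $P\cdot C_i=2g_i-2+d_{ij}>0$, there are sections $\sigma,\sigma'$ of $\mu P$ whose ratio $\varphi$ is not constant on $C_i$. In other words,
\begin{equation}\label{phi}
y\text{ is algebraic over }L_b(y_i,\varphi).
\end{equation}

\medskip
\noindent\emph{Step 4: the chain.} By Steps 1 and 2 we can choose non-conic indices $i_0,\dots,i_N$ such that all pairs $(i_{t-1},i_t)$ are good. Build the chain with these indices. Fix $t$ with $1<t<N$, and let $S,\sigma,\sigma',\varphi_t$ be the data of Step 3 for block $t$. Use the setting \eqref{rows} with $L=L_{b^t}$ and the rows of all the other blocks. The links $\xi_{t-1},\xi_t$ are now functions on $S$, and they enter through $h_{t-1}=\pm f(\xi_{t-1})$ and $h_{t+1}=\pm f(\xi_t)$. The rows form two paths with no common variable. We read each of them towards block $t$.

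Let $w$ be a divisorial valuation of $L_e(y^1,\dots,y^N)/L_e$, and let $p,p'\ge0$ be the pole orders of $\xi_{t-1},\xi_t$. A combination of rows with no variable from $\Pi_1$ splits into one such combination for each path. If it involves $h_{t-1}$, then $p=0$, and likewise for $h_{t+1}$ and $p'$. So Lemma \ref{level} applies.

By \eqref{path} with $m=k+1$, each path that meets $\Pi_n$ contributes at least $1$ to $k\rk\Pi_n-|\Pi_n|$. The first path meets $\Pi_n$ for all $n\le p$, and the second for all $n\le p'$. Moreover $\iota=1$ if $p+p'>0$. Thus either $\Pi_1=\emptyset$, $p=p'=0$ and $[\theta]$ is integral, or $[\theta]$ has level at least $1+p+p'$. In both cases $\rho([\theta])$ has order at least $p+p'$ along $w$.

Write $\sigma=\psi\theta^\mu$. Then $w(\psi)\ge-\mu(p+p')$. The form $\psi\rho([\theta])^\mu$ does not depend on the choice of $\theta$, and we have shown that it has no pole along any $w$. The same holds for $\sigma'$. Hence $\varphi_t$ is a ratio of regular pluricanonical forms of $L_e(y^1,\dots,y^N)/L_e$.

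This is true for every $t$ with $1<t<N$. Applying \eqref{phi} block by block, we see that all $y^t$ are algebraic over $L_e(\varphi_2,\dots,\varphi_{N-1})$. Lemma \ref{uniform} now contradicts \eqref{positive}.
\end{proof}

\section{The energy of higher powers}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that the bound $\T_s(A)\ll_{k,\eps}|A|^{s+\eps}$ fails for some $s\le k$, and take the least such $s$. Clearly $s\ge2$. There are polynomials $f_n$ of degree $k$ and finite sets $X_n\subset\Q$, with $f_n$ injective on $X_n$ and $\nu_n=|X_n|\to\infty$, such that
\[
\T_s(f_n(X_n))=\nu_n^{s+\eta+o(1)},\qquad\eta>0 .
\]
Pass to the ultraproducts $f$ and $X$. Call $z\in X^{2s}$ \emph{extremal} if $\sum\pm f(z_i)=0$ for some choice of signs and $\delta(z)=s+\eta$. Such tuples exist.

\medskip
\noindent\emph{Step 1: any $s+1$ coordinates of an extremal tuple are free.} For $I\subset[2s]$ let $c_I$ be the signed sum over $I$, and put $\Delta(I)=\delta(z_I)+\delta(z_I/c_I)$. If $z'_I$ is an independent copy of $z_I$ over $c_I$, then $(z_I,z'_I)$ satisfies a signed relation and has dimension $\Delta(I)$. By \eqref{signs} and the minimality of $s$,
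\[
\Delta(I)\le s+\eta\quad\text{if }|I|=s,\qquad\Delta(I)\le s-1\quad\text{if }|I|=s-1 .
\]
Split $[2s]$ as $I\cup\{j\}\cup R$ with $|I|=s$. The sum over a set of indices is determined by the other coordinates. Hence
\[
\delta(z)\le\delta(z_I)+\delta(z_j/z_I)+\delta(z_R/c_R),\qquad\delta(z)\le\delta(z_R)+1+\delta(z_I/c_I).
\]
Adding these inequalities, we obtain
\begin{equation}\label{free}
\delta(z_j/z_I)\ge\eta\qquad(|I|=s,\ j\notin I).
\end{equation}
Let $y$ consist of $s+1$ coordinates and $b$ of the other $s-1$. Then $y$ is free and $\delta(y/b)\ge1+\eta$. By Proposition \ref{short}(i) we have $s=k$.

For complementary $k$-sets $I,I'$ we have in the same way $\Delta(I)+\Delta(I')\ge2\delta(z)$. So the tuple $(z_I,z'_I)$ is extremal too. Replacing $z$ by it and renumbering, we may assume that $z_1$ and $z_2$ have the same type.

\medskip
\noindent\emph{Step 2: a stationary column.} Put $u^1=z$, and let $u^2$ be an independent copy of $z$ with $u^2_1=u^1_2$. Given $u^1,\dots,u^n$, choose $u^{n+1}$ independent of $u^1$ over $u^2,\dots,u^n$, so that $(u^2,\dots,u^{n+1})$ has the type of $(u^1,\dots,u^n)$. By induction this is a chain with links $u^j_2=u^{j+1}_1$, and the type of an interval depends only on its length.

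Let $a\in\{3,4\}$. The numbers $\kappa_n=\delta(u^1/u^1_1,u^1_a,\dots,u^n_a)$ do not increase. Put $U=(u^1,\dots,u^N)$ and $U_a=(u^1_a,\dots,u^N_a)$. By the Markov property and stationarity,
\[
\delta(u^j/u^1,\dots,u^{j-1},u^j_1,U_a)=\kappa_{N-j+1}.
\]
Summing over $j$ and using \eqref{chain}, we get $\kappa_1+\dots+\kappa_N=\delta(U/u^1_1,U_a)\ge N(k-2+\eta)$. This holds for all $N$, so $\kappa_n\ge k-2+\eta$ for every $n$.

\medskip
\noindent\emph{Step 3: the grid and its genericity.} Form a chain of $N$ copies of the column $U$, using the links $U_4$ and $U_3$ in turn. We get a copy $z^v$ of $z$ at each node $v=(t,j)$ of the $N\times N$ grid, where $t$ is the number of the column. Adjacent nodes share one coordinate. By \eqref{chain} the whole array has dimension at least $N^2(k-2+\eta)$.

Order the nodes lexicographically. For $v$ in column $t$ put $(a,a')=(3,4)$ if $t$ is odd and $(a,a')=(4,3)$ if $t$ is even. Thus the coordinates $1$ and $a$ point to earlier neighbors, and $2$ and $a'$ to later ones. Let $b_v$ consist of all earlier tuples, the $a$th coordinates of the whole column $t$, and $z^v_1$. By Step 2, the Markov property and \eqref{free} with $k\ge3$,
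\begin{equation}\label{node}
\delta(z^v/b_v)\ge k-2+\eta,\qquad\delta(z^v_{a'}/b_v,z^v_2)=\delta(z_{a'}/z_1z_2z_a)\ge\eta .
\end{equation}

Consider the $2k-2$ coordinates of $z^v$ other than $z^v_1$ and $z^v_a$. Adjoin any $k-3$ of them to $b_v$. The remaining $k+1$ form a free tuple of dimension at least $1+\eta$ over the enlarged base, so Proposition \ref{short}(ii) applies to them. Its first claim shows that any $k-2$ of the $2k-2$ coordinates are algebraically independent over $L_{b_v}$. Its second claim then shows that their total transcendence degree is at least $(k-3)+3=k$. In particular $z^v_2$ is transcendental over $L_{b_v}$, and by \eqref{node} the pair $z^v_2,z^v_{a'}$ is algebraically independent. Extend this pair to $k$ algebraically independent coordinates, and call the $k-2$ new ones \emph{private}.

Let $x$ list the private coordinates of all nodes and the coordinates shared by adjacent nodes. By construction, the coordinates of $x$ are algebraically independent over $L_\emptyset$. Let $b$ list all other coordinates. There are $k-2$ of them at each node and $4N$ more on the boundary. So for large $N$
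\begin{equation}\label{gridpos}
\delta(x/b)\ge N^2(k-2+\eta)-N^2(k-2)-4N>0 .
\end{equation}

\medskip
\noindent\emph{Step 4: general type.} The relation at the node $v$ gives a row $c_v=\sum\pm f(x_i)$ with $c_v\in\acl(b)$. The rows are linearly independent, since each has a private variable. We check \eqref{excess}.

Regard the shared variables of $\Pi$ as edges of the grid, and split the nodes met by $\Pi$ into connected components. Rank and size add over components. Suppose that a component has $n$ nodes and $l$ edges. A node has at most one edge going right and one going up, and some node lacks the first and some node lacks the second. So $l\le2n-2$. If the component contains a private variable of $\Pi$, then its rank is $n$, and it contributes at least
\[
kn-(k-2)n-l\ge2 .
\]
Otherwise every node has degree at least two, so $n\ge4$. The rank is at least $n-1$, and the contribution is at least $k(n-1)-(2n-2)\ge n-1\ge3$.

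Lemma \ref{criterion} now gives $x\in\acl(b)$, which contradicts \eqref{gridpos}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For $s\le k$ use $\|F_A\|_{2s}\le\|F_A\|_{2k}$, and for $s>k$ use $|F_A|\le|A|$. The Cauchy--Schwarz inequality gives $|kA|\ge|A|^{2k}/\T_k(A)$. Finally, by the Cauchy--Schwarz and H\"older inequalities,
\[
\frac{|A|^2|H|^2}{|A+H|}\le\|F_AF_H\|_2^2\le\|F_A\|_{2k}^2\,\|F_H\|^2_{2k/(k-1)}\ll|A|^{1+\eps}|H|^{1+1/k}.\qedhere
\]
\end{proof}

\section{Square sums and sum-product along a matching}

\begin{proof}[Proof of Theorem \ref{squares}]
Suppose that the first claim fails. Take a sequence of counterexamples, scale $\delta$ by $n$, and let $X$ be the ultraproduct of the sets $A\cup(-B)$. There are $a,b\in X$ such that $a-b$ is a square and $\gamma=\delta(a,b)>3/2$. Put $\eta=2\gamma-3>0$.

Let $b'$ be an independent copy of $b$ over $a$, and let $a'$ be an independent copy of $a$ over $(b,b')$. Then
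\[
\delta(a'/abb')=\delta(a/a'bb')=\delta(a/bb')\ge2\gamma-\delta(a)-2\delta(b)\ge\eta .
\]
Also $\delta(aa'bb')\ge4\gamma-2\delta(a)-2\delta(b)$, while $\delta(aa'b)$ and $\delta(aa'b')$ are at most $2\gamma-\delta(b)$. So each of $a,a',b,b'$ has dimension at least $\eta$ over the other three.

Form a chain of $N$ copies of this quadruple, using the links $(b,b')$ and $(a,a')$ in turn. We get a graph $G$ with layers $V_0,\dots,V_N$ of two vertices each, in which consecutive layers are completely joined. The vertices are algebraically independent over $\Q$. For every edge $e=vv'$ there is $y_e\in\K$ with $y_e^2=\pm(v-v')$. For large $N$,
\begin{equation}\label{sqpos}
\delta\big((y_e)/V_0V_N\big)\ge2N\eta-2>0 .
\end{equation}
Put $L_0=\overline{\Q(V_0,V_N)}$ and $\omega=\bigwedge dv/\prod_ey_e$, where $v$ runs over the inner vertices. Let $G^*$ be the graph obtained by identifying the four vertices of $V_0\cup V_N$. For every spanning tree $\mathcal T$ of $G^*$,
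\[
\omega=\text{const}\cdot\frac{\prod_{e\in\mathcal T}y_e^2}{\prod_ey_e}\bigwedge_{e\in\mathcal T}\dlog y_e .
\]
Let $w$ be an integer-valued valuation of $L_0((y_e))$ that is trivial on $L_0$. Choose $\mathcal T$ greedily, taking the edges in decreasing order of $w(y_e)$. Put $Z_n=\{e:w(y_e)\ge n\}$ and $\Pi_n=\{e:w(y_e)\le-n\}$. The level of $\omega$ is at least
\[
\sum_{n\ge1}\big(2|\mathcal T\cap Z_n|-|Z_n|\big)+\sum_{n\ge1}\big(|\Pi_n|-2|\mathcal T\cap\Pi_n|\big).
\]

A component of $Z_n$ in $G$ contains at most one vertex of $V_0\cup V_N$, since the differences of these vertices are units. So a component with $l\ge2$ vertices contains $l-1$ edges of $\mathcal T$. It has at most $2l-3$ edges, because each vertex has at most two neighbors in earlier layers. Hence a non-empty $Z_n$ contributes at least $1$.

Now let $\Pi_n\ne\emptyset$, and let $G^*\setminus\Pi_n$ have $q+1$ components, so that $|\mathcal T\cap\Pi_n|=q$. By the ultrametric inequality every edge of $\Pi_n$ joins two different components, so $q\ge1$. At least four edges leave any non-empty set of inner vertices, two from its first layer and two from its last. So at least four edges leave each component, and $|\Pi_n|\ge2q+2$. Hence a non-empty $\Pi_n$ contributes at least $2$.

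It follows that $\omega$ and all $y_e\omega$ have level at least $1$, unless all $y_e$ are units, in which case these forms are integral. Lemmas \ref{restrict} and \ref{uniform} give $y_e\in\acl(V_0,V_N)$ for all $e$, contrary to \eqref{sqpos}. This proves the first claim.

For the second, let $A=\{(a_i+b_i)^2\}$ and $B=\{-4a_ib_i\}$. The number $(a_i+b_i)^2-4a_ib_i$ is a square, and each element of $A\times B$ comes from at most four pairs $(a_i,b_i)$. Therefore $n\ll(|A|+|B|)^{3/2+\eps}$.
\end{proof}

\bigskip
\noindent{\bf Question.} For $2k-4<p<2k$ the bounds above lose a factor $|A|^\eps$. Does the Bombieri--Lang conjecture imply that the $k$th powers form a $\Lambda(p)$-set in this range as well?

\end{document}
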